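\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\gaprs}{\textup{\textsc{GapRS}}}
\newcommand{\gapbs}{\textup{\textsc{GapBS}}}

\title{Optimal Hardness of Approximate Reed-Solomon Decoding,\\ and Blocking Sets}
\author{Claude}
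\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Reed-Solomon code of length $N$ and dimension $K$, classical algorithms correct $(N-K)/2$ errors, and interpolation finds a codeword within distance $N-K$ of any word. Together they approximate the nearest codeword within a factor of $2$. Guruswami and Vardy proved that decoding is NP-hard at radius $N-K-1$ and asked for hardness at smaller radii. Later work reached $N-K-N^{\alpha}$ for every $\alpha<1/2$, which is still $(1-o(1))(N-K)$.

We show that the factor $2$ is optimal under the Exponential Time Hypothesis (ETH). For every $\eps>0$ and every fixed positive characteristic, no polynomial-time algorithm distinguishes words within distance $(\frac12+\eps)(N-K)$ of the code from words at distance more than $(1-\eps)(N-K)$, unless ETH fails. Thus one family of instances is hard at essentially all radii between the unique decoding radius and the covering radius. The reduction is deterministic. A randomized version produces codes with $N-K\ge N^{1-\gamma}$, for any $\gamma>0$.

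The proof connects decoding to \emph{blocking sets} in finite projective spaces. We construct a received word for which every error pattern of weight below $(1-\eps)(N-K)$ must meet many subspaces of a given codimension. We then show that finding small sets with this property is hard, up to the same factor of $2$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Two algorithms for Reed-Solomon codes \cite{RS60} are as old as the codes themselves. One corrects errors up to half the minimum distance. The other interpolates through as many positions as the dimension allows and ignores the rest. In this paper we show that, in the worst case, efficient algorithms can do essentially nothing more. Once the number of errors is slightly larger than half the minimum distance, it is hard even to find a codeword noticeably better than the interpolant.

Let $\F$ be a finite field and let $\cD=\{\alpha_1,\dots,\alpha_N\}$ consist of $N$ distinct elements of $\F$. The Reed-Solomon code of dimension $K$ on $\cD$ is
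\[
RS_{\cD,K}=\{(f(\alpha_1),\dots,f(\alpha_N)) : f\in\F[Y],\ \deg f<K\}.
\]
Its \emph{rate} is $K/N$ and its \emph{redundancy} is $N-K$. We write $\Delta(y,RS_{\cD,K})$ for the Hamming distance from $y\in\F^N$ to the nearest codeword. \emph{Bounded Distance Decoding} (BDD) at radius $\lambda$ asks whether this distance is at most $\lambda$.

BDD is efficiently solvable up to radius $(N-K)/2$ \cite{Pet60,WB86}, and further up to the Johnson radius $N-\sqrt{NK}$ \cite{Sud97,GS99}. At the covering radius $N-K$ the answer is always yes. Guruswami and Vardy \cite{GV05} proved NP-hardness at radius $N-K-d$ for $d=1$, and posed the problem of proving hardness at smaller radii. Gandikota, Ghazi and Grigorescu \cite{GGG18} reached $d=\Theta(\log N/\log\log N)$, and $d=\Theta(\log N)$ under quasipolynomial-time reductions. Wan and Zhang \cite{WZ26} recently reached $d=\lfloor N^{\alpha}\rfloor$ for every rational $0<\alpha<1/2$. In these results the hard radius is $(1-o(1))(N-K)$. They do not exclude an algorithm that corrects $0.99(N-K)$ errors in every Reed-Solomon code, or one that approximates the distance to the code within a factor of $1.01$.

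We study the following promise problem, for a constant $0<\eps<1/4$.

\begin{itemize}
\item[] {\bf Problem} {\em Gap Decoding of Reed-Solomon codes} ($\gaprs(\eps)$)
\item[] {\bf Input} A set $\cD\subseteq\F$ of size $N$, an integer $K<N$, and a word $y\in\F^N$
\item[] {\bf Goal} Distinguish between the cases\\
YES: $\Delta(y,RS_{\cD,K})\le(\frac12+\eps)(N-K)$,\qquad NO: $\Delta(y,RS_{\cD,K})>(1-\eps)(N-K)$
\end{itemize}

An algorithm for BDD at any one radius between the two thresholds solves $\gaprs(\eps)$. If $\eps$ is replaced by $0$ in the first threshold, the problem is solved by unique decoding. If it is replaced by $0$ in the second, there are no NO instances.

\subsection{Contributions}

Our main result is that $\gaprs(\eps)$ is hard for every $\eps$, assuming the Exponential Time Hypothesis (ETH) \cite{IP01}. By the sparsification lemma \cite{IPZ01}, ETH says that for some $\delta>0$, 3-SAT on formulas with $n$ clauses cannot be decided in time $O(2^{\delta n})$.

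\begin{theorem}\label{thm:main}
Fix a prime $p$ and $0<\eps<1/4$. There is a deterministic reduction, running in time $2^{O(n^{6/7})}$, from 3-SAT with $n$ clauses to $\gaprs(\eps)$ over fields of characteristic $p$ and size $2^{\poly(N)}$. Hence, under ETH, there is $c>0$ such that $\gaprs(\eps)$ over such fields cannot be solved in time $N^{c(\log N)^{1/6}}$.

Equivalently, the same lower bound holds for the following Polynomial Reconstruction problem. Given $N$ points of $\F\times\F$ with distinct first coordinates, decide whether some polynomial of degree less than $K$ passes through at least $K+(\frac12-\eps)(N-K)$ of them, or every such polynomial passes through fewer than $K+\eps(N-K)$.
\end{theorem}

This determines how well the nearest codeword can be approximated. For the upper bound, run a unique decoder, and interpolate through $K$ positions if it fails. In the second case the output is within distance $N-K$ and the optimum exceeds $(N-K)/2$. For the lower bound, note that $(1-\eps)/(\frac12+\eps)\to2$ as $\eps\to0$.

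\begin{corollary}\label{cor:two}
The nearest codeword problem for Reed-Solomon codes has a polynomial-time $2$-approximation algorithm. Under ETH, for every prime $p$ and every $\eps>0$, it has no polynomial-time $(2-\eps)$-approximation algorithm in characteristic $p$.
\end{corollary}

The codes in Theorem~\ref{thm:main} have redundancy $N^{o(1)}$. With randomness we can make the redundancy almost linear, so that the additive gap $d$ is also large. Randomized ETH is the version of ETH for bounded-error randomized algorithms.

\begin{theorem}\label{thm:large}
Fix a prime $p$, $0<\eps<1/4$ and $0<\gamma<1$. There is a randomized reduction, running in time $2^{O(n^{4/5})}$, from 3-SAT with $n$ clauses to $\gaprs(\eps)$ with $N-K\ge N^{1-\gamma}$, over fields of characteristic $p$ and size $2^{O(N)}$. It errs only on unsatisfiable formulas, with probability at most $2^{-N}$. Hence, under randomized ETH, there is $c>0$ such that these instances cannot be solved in time $N^{c(\log N)^{1/4}}$.
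\end{theorem}

Our reductions take subexponential time, so we do not prove NP-hardness, and our hypothesis is stronger than those of \cite{GV05,GGG18,WZ26}. As in those works, the field is large and the evaluation set is chosen by the reduction. The rate of our codes tends to $1$. A rate close to $1$ is necessary for small $\eps$, because at rate $R$ decoding to the Johnson radius gives a $(1+\sqrt R)$-approximation. For our codes the Johnson radius is $(\frac12+o(1))(N-K)$, so hardness begins immediately above it.

The reduction passes through a problem in finite geometry. A \emph{point} of a vector space over $\F_Q$ is a one-dimensional subspace. Given an integer $k$, a set of points is \emph{blocking} if every subspace of codimension at most $k-1$ contains one of them. The $(Q^k-1)/(Q-1)$ points of a $k$-dimensional subspace form a blocking set, and these are the smallest blocking sets \cite{BB66}. For large $Q$ their size is about $Q^{k-1}$.

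\begin{itemize}
\item[] {\bf Problem} {\em Gap Blocking Set over $\F_Q$} ($\gapbs(\eps)$)
\item[] {\bf Input} A set $\cP$ of points of $\F_Q^M$, and an integer $2\le k\le M$
\item[] {\bf Goal} Distinguish between the cases\\
YES: $\cP$ contains all the points of some $k$-dimensional subspace,\\
NO: $\cP$ contains no blocking set of size at most $(2-\eps)Q^{k-1}$
\end{itemize}

\begin{theorem}\label{thm:bs}
Fix $0<\eps<1/4$ and a prime power $Q\ge2/\eps$. There is a deterministic reduction, running in time $2^{O(n^{6/7})}$, from 3-SAT with $n$ clauses to $\gapbs(\eps)$ over $\F_Q$.
\end{theorem}

\subsection{Proof Overview}

A reduction with a gap close to $2$ has to control error patterns that are almost twice as large as the intended ones, with arbitrary error values. We do not classify these patterns. We show that they are blocking sets, and that a small blocking set has enough linear structure to reveal a satisfying assignment.

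\paragraph{From error patterns to blocking sets}
Let $\Theta=(\Theta_1,\dots,\Theta_M)$ be indeterminates. We give the point spanned by $u\in\F_Q^M$ the evaluation point $(u\cdot\Theta)^{Q-1}$. A set $S$ of $w$ points then has an error locator $A_S(Y)$, the monic polynomial whose roots are its evaluation points. If $S$ is a subspace, then $A_S$ comes from a linearized polynomial, and its leading term is followed by a long run of zero coefficients. We choose the received word so that every $k$-dimensional subspace in $\cP$ is an error pattern, and so that the locator of any error pattern has a run of zero coefficients in a prescribed place.

The main algebraic step is that such a run forces $S$ to be blocking whenever $w<2Q^{k-1}$. We illustrate this for $k=2$. Here $Q<w<2Q$, and the run includes the coefficient of $Y^Q$. Suppose that $S$ misses the hyperplane $u\cdot\theta=0$, where $\theta\in\F_Q^M$. Substituting $\Theta=\theta$ turns $A_S$ into $(Y-1)^w=(Y^Q-1)(Y-1)^{w-Q}$. The coefficient of $Y^Q$ in this polynomial is $\pm1$, a contradiction. For general $k$ we use induction on the codimension, and follow the order of vanishing at $Y=0$ of the part of $A_S$ above the run.

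\paragraph{From blocking sets to affine maps}
Write $\F_Q^M=B\oplus V$ with $\dim B=k$, and think of $(b,v)$ as a question $b$ with an answer $v$. The intended subspaces are graphs of linear maps $B\to V$. A large $V$ has many subspaces that say nothing about the formula, so we leave the points of $V$ out of $\cP$.

Let $S\subseteq\cP$ be blocking, and let $\xi$ be the number of its points in a suitable random subspace. Then $\xi\ge1$ always, while $\E\xi\le2-\eps$. The nonnegative quantity $(\xi-1)(\xi-4)^2$ would have negative expectation if the first three moments of $\xi$ were those of a Poisson variable with mean less than $2$. So $S$ has many collinear triples. Standard additive combinatorics then gives a map $B\to V$, affine over the prime field $\F_p$, whose graph has a constant fraction of its vectors on points of $S$.

\paragraph{A test that is sound against affine maps}
It remains to design a test on a single pair $(b,v)$ of total length $o(n)$. If the formula is satisfiable, some linear map should always pass. Otherwise, every $\F_p$-affine map should almost always fail. We arrange the assignment in a matrix $X$ with few columns. The question consists of two vectors $z$ and $t$. The answer contains $Xz$, together with the quadratic forms in $z$ obtained by combining the constraints with coefficients $t$. The dependence of an affine map on $t$ is the same for all $z$, so a cheating map cannot adapt these forms to the pair $(z,t)$.

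\paragraph{Finite fields}
Finally we replace $\Theta$ by elements of a finite field. Random elements work. For a deterministic choice, we use that the argument needs only a restricted family of subspaces, and that $k$ can be made as small as $\sqrt M$.

\subsection{Related Work}

The reductions of \cite{GGG18,WZ26} go through Moments Subset Sum. The first uses explicit solutions of Prouhet-Tarry-Escott systems, and the second uses point counts over finite fields. Cheng and Wan \cite{CW07,CW10} reduce discrete logarithms to the decoding of full-length Reed-Solomon codes. We know of no earlier published result that rules out a constant approximation factor for Reed-Solomon codes under P${}\ne{}$NP or ETH. For general linear codes, every constant factor is NP-hard \cite{ABSS97}.

Over prime fields, Reed-Solomon codes of any constant rate can now be list decoded in polynomial time at any constant gap from capacity. This is due to Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26}; see also Jeronimo \cite{Jer26}. Small characteristic behaves differently. Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR10} used subspace polynomials to construct superpolynomial lists, and such lists have since been found at constant rate just beyond the Johnson radius \cite{AGG26,Zhu26}. Large lists do not by themselves make it hard to find one close codeword. The completeness of our reduction uses the observation of \cite{BKR10} that subspace polynomials share their top coefficients.

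The link between blocking sets and lacunary polynomials goes back to R\'edei \cite{Red70}, and was developed by Blokhuis, Sz\H{o}nyi and others \cite{Blo02,Szo97,LSV08}. That theory derives a lacunary polynomial from a blocking set, and the bound $2Q^{k-1}$ already appears there. We need the opposite implication. Sziklai's linearity conjecture \cite{Szi08} concerns the exact structure of minimal blocking sets of size less than about $\frac32Q^{k-1}$. We prove and use a much weaker structural statement, which holds up to size $(2-\eps)Q^{k-1}$.

The passage from additive triples to an affine map follows Gowers \cite{Gow98} and Samorodnitsky \cite{Sam07}. Our test uses Freivalds' matrix check \cite{Fre77} and random linear combinations of quadratic equations, as in the Hadamard-based PCP of \cite{ALMSS98}. Having the prover supply the cross terms of a random combination of witnesses is also the idea behind folding schemes \cite{KST22}.

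\section{Preliminaries}\label{sec:prelim}

Throughout, $Q$ is a fixed power of the prime $p$, and
\[
U=B\oplus V,\qquad B=\F_Q^k,\qquad V=\F_Q^m,\qquad M=k+m,\qquad k\ge2 .
\]
We write $\langle u\rangle$ for the point spanned by $u\ne0$, and $\PP(W)$ for the set of points of a subspace $W$. A $j$-dimensional space has $e_j=(Q^j-1)/(Q-1)$ points. Note that
\[
e_{j+1}-e_j=Q^j\qquad\text{and}\qquad Q^{k-j}e_j=e_k-e_{k-j}.
\]
We will use two known results.

\begin{fact}[\cite{Ore33}]\label{fact:ore}
Let $E$ be an $\F_Q$-subspace of dimension $j\ge1$ in an integral domain containing $\F_Q$. Put $\Lambda_E(Y)=\prod_{\langle x\rangle\in\PP(E)}(Y-x^{Q-1})$. Then $\Lambda_E(0)\ne0$ and $\deg(\Lambda_E-Y^{e_j})\le e_{j-1}$.
\end{fact}

Indeed, $T\Lambda_E(T^{Q-1})=\prod_{x\in E}(T-x)$, and this polynomial involves only the monomials $T^{Q^i}$.

\begin{theorem}[Balog-Szemer\'edi-Gowers \cite{BS94,Gow98}, combined with Ruzsa \cite{Ruz99}]\label{thm:bsg}
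For every prime $p$ and $\beta>0$ there is $\beta'>0$ with the following property. Let $\Gamma$ be a finite nonempty subset of a vector space over $\F_p$, in which $u_1+u_2=u_3+u_4$ has at least $\beta|\Gamma|^3$ solutions. Then there is a subspace $H$ with $|H|\le|\Gamma|/\beta'$, one of whose cosets contains at least $\beta'|\Gamma|$ elements of $\Gamma$.
\end{theorem}

The deterministic reduction uses only the following subspaces.

\begin{definition}
Let $1\le s\le k-1$. A subspace of $U$ is \emph{$s$-standard} if it has the form
\[
\{(b,v)\in U:\ \Phi_1(b)=0,\ \Phi_2(b,v)=0\}
\]
for linear maps $\Phi_1:B\to\F_Q^{k-1-s}$ and $\Phi_2:U\to\F_Q^s$. A set of points is \emph{$s$-blocking} if every $s$-standard subspace contains one of them.
\end{definition}

An $s$-standard subspace has codimension at most $k-1$, so every blocking set is $s$-blocking. Also, an $s'$-standard subspace is $s$-standard whenever $s'\le s$.

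Let $\Theta=(\Theta_1,\dots,\Theta_M)$ be indeterminates. For a point $P=\langle u\rangle$ and a set $S$ of points, define
\[
a_P=(u\cdot\Theta)^{Q-1},\qquad A_S(Y)=\prod_{P\in S}(Y-a_P)\in\F_Q[\Theta][Y].
\]
The polynomial $a_P$ does not depend on the choice of $u$. For a subspace $W\subseteq U$, let $I_W\subseteq\F_Q[\Theta]$ be the ideal generated by the forms $u\cdot\Theta$ with $u\in W$. The quotient $\F_Q[\Theta]/I_W$ is a polynomial ring, and $u\mapsto u\cdot\Theta$ embeds $U/W$ in it.

\begin{definition}
Let $S$ be a set of $w$ points, where $e_k\le w<2Q^{k-1}$. The \emph{middle coefficients} of $S$ are the coefficients of $Y^i$ in $A_S$ for $w-Q^{k-1}<i<e_k$. We call $S$ \emph{lacunary modulo $W$} if all its middle coefficients lie in $I_W$.
\end{definition}

The next proposition is the algebraic core of the paper. It is proved in Section~\ref{sec:helpers}.

\begin{proposition}\label{prop:blocking}
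If $S$ is lacunary modulo a subspace $W$ of codimension $j\le k-1$, then $W$ contains at least $e_{k-j}\ge1$ points of $S$.
\end{proposition}

We now turn a set of points into a decoding instance. Put
\[
r=e_k+Q^{k-1}-1 .
\]
Let $\cP\subseteq\PP(U)$ have size $N>r$. Let $\F$ be an extension of $\F_Q$, and let the coordinates of $\theta\in\F^M$ be linearly independent over $\F_Q$. The elements $a_P(\theta)$ are then distinct, since $x^{Q-1}=x'^{Q-1}\ne0$ implies $x/x'\in\F_Q$. Set
\[
\cD=\{a_P(\theta):P\in\cP\},\qquad K=N-r,\qquad Z(Y)=\prod_{\alpha\in\cD}(Y-\alpha).
\]
Write $Z=Y^{e_k}g+Z_0$ with $\deg Z_0<e_k$. The received word is $y=(g(\alpha))_{\alpha\in\cD}$.

\begin{lemma}\label{lem:code}
Let $w=\Delta(y,RS_{\cD,K})$.
\begin{enumerate}[(a)]
\item If $\cP$ contains all the points of a $k$-dimensional subspace, then $w\le e_k$.
\item If $w<2Q^{k-1}$, then $w\ge e_k$, and there is a set $S\subseteq\cP$ of size $w$ whose middle coefficients all vanish at $\theta$.
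\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Fact~\ref{fact:ore}, the points of the subspace give a factor $Y^{e_k}+\Lambda_0$ of $Z$ with $\deg\Lambda_0\le e_{k-1}$. Write $Z=(Y^{e_k}+\Lambda_0)Z_1$. Then $f=g-Z_1$ is the quotient of $\Lambda_0Z_1$ on division by $Y^{e_k}$, so
\[
\deg f\le e_{k-1}+(N-e_k)-e_k=K-1 .
\]
The polynomials $f$ and $g$ agree at the $N-e_k$ roots of $Z_1$.

(b) Let $f$ give a nearest codeword, let $S\subseteq\cP$ index the $w$ positions where $f$ and $g$ differ, and let $A\in\F[Y]$ be $A_S$ evaluated at $\Theta=\theta$. Then $g-f=\Omega\cdot Z/A$ for some $\Omega\in\F[Y]$. Since $\deg g=N-e_k\ge K>\deg f$, we have $\Omega\ne0$ and $\deg\Omega=w-e_k$. In particular $w\ge e_k$. Moreover,
\[
Z\cdot(A-Y^{e_k}\Omega)=A\cdot\bigl(Z-Y^{e_k}(g-f)\bigr)=A\cdot(Z_0+Y^{e_k}f).
\]
The right side has degree at most $w+e_k+K-1$. Hence $\deg(A-Y^{e_k}\Omega)\le w+e_k-r-1=w-Q^{k-1}$, and so $A$ has no term $Y^i$ with $w-Q^{k-1}<i<e_k$.
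\end{proof}

To combine this with Proposition~\ref{prop:blocking}, we need a sufficiently generic $\theta$.

\begin{lemma}\label{lem:theta}
Let $1\le s\le k-1$. In deterministic time $Q^{O(k^2+sM)}$ one can construct an extension $\F$ of $\F_Q$ of degree $Q^{O(k^2+sM)}$, and $\theta\in\F^M$, with the following property. If $c\in\F_Q[\Theta]$ has degree less than $2Q^k$ and $c(\theta)=0$, then $c\in I_W$ for every $s$-standard subspace $W$. The coordinates of $\theta$ are linearly independent over $\F_Q$.
\end{lemma}

\begin{proof}
Put $D=2Q^k$. There are $J\le Q^{k^2+sM}$ pairs $(\Phi_1,\Phi_2)$. We regard each as a linear map $\Phi:U\to\F_Q^{k-1}$, whose kernel is the corresponding standard subspace. Let $u_1,\dots,u_M$ be the standard basis of $U$, and define
\[
\theta_i^\Phi(T)=\sum_{j=1}^{k-1}\Phi(u_i)_j\,T^{D^{j-1}}\in\F_Q[T].
\]
The substitution $\Theta_i\mapsto\sum_j\Phi(u_i)_jT_j$ into a polynomial ring in $k-1$ variables has kernel $I_{\ker\Phi}$ and does not increase degrees. The further substitution $T_j\mapsto T^{D^{j-1}}$ is injective on polynomials of degree less than $D$. So if $\deg c<D$ and $c\notin I_{\ker\Phi}$, then $c(\theta^\Phi(T))$ is a nonzero polynomial of degree less than $D^{k-1}$.

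By exhaustive search, find $J$ distinct monic irreducible polynomials $\pi_\Phi\in\F_Q[T]$ of degree $O(\log J)$. The powers $\pi_\Phi^{D^{k-1}}$ are pairwise coprime, and the sum $D'$ of their degrees is $Q^{O(k^2+sM)}$. By the Chinese Remainder Theorem, compute $\theta_i(T)$ of degree less than $D'$ with
\[
\theta_i(T)\equiv\theta_i^\Phi(T)\pmod{\pi_\Phi^{D^{k-1}}}\qquad\text{for all }\Phi .
\]
Let $\F=\F_Q[T]/(\pi)$, where $\pi$ is irreducible of degree $DD'$. Since $Q$ is fixed, such a $\pi$ can be found deterministically in time $\poly(DD')$ \cite{Sho90}. Let $\theta_i$ be the class of $\theta_i(T)$.

Suppose that $\deg c<D$ and $c(\theta)=0$. The polynomial $c(\theta(T))$ has degree less than $DD'$, so it is zero. Thus each $c(\theta^\Phi(T))$ is divisible by a polynomial of degree at least $D^{k-1}$, which forces $c\in I_{\ker\Phi}$. Finally, every $u\ne0$ lies outside some $s$-standard subspace. Taking $c=u\cdot\Theta$ shows that $u\cdot\theta\ne0$.
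\end{proof}

\begin{lemma}\label{lem:tors}
Let $0<\eps<1/4$, $Q\ge2/\eps$ and $|\cP|>r$. Construct $(\cD,K,y)$ as above, with $\theta$ from Lemma~\ref{lem:theta}. If $\cP$ contains all the points of a $k$-dimensional subspace, this is a YES instance of $\gaprs(\eps)$. If $\cP$ contains no $s$-blocking set of size at most $(2-\eps)Q^{k-1}$, it is a NO instance.
\end{lemma}

\begin{proof}
We have $Q^{k-1}+1\le e_k\le(1+2/Q)Q^{k-1}\le(1+\eps)Q^{k-1}$. So $2Q^{k-1}\le r\le(2+\eps)Q^{k-1}$, which gives
\begin{equation}\label{eq:thresholds}
e_k\le(\tfrac12+\eps)r\qquad\text{and}\qquad(1-\eps)r\le(2-\eps)Q^{k-1}.
\end{equation}
The first statement follows from Lemma~\ref{lem:code}(a). For the second, suppose that the distance is at most $(1-\eps)r$. Lemma~\ref{lem:code}(b) gives $S\subseteq\cP$ of size at most $(2-\eps)Q^{k-1}$ whose middle coefficients vanish at $\theta$. These coefficients have degree at most $(Q-1)|S|<2Q^k$. By Lemma~\ref{lem:theta}, $S$ is lacunary modulo every $s$-standard subspace. By Proposition~\ref{prop:blocking} it is $s$-blocking, a contradiction.
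\end{proof}

\section{Reduction from 3-SAT to Gap Blocking Set}\label{sec:reduction}

The design of the reduction is determined by the following structural statement, which is proved in Section~\ref{sec:helpers}. A map is \emph{$\F_p$-affine} if it is the sum of an additive map and a constant.

\begin{proposition}\label{prop:affine}
For every $Q$ and $0<\eps<1$ there are $\eta\in(0,1)$ and integers $k_0>s\ge1$ such that the following holds for all $k\ge k_0$ and all $m$. Let $S\subseteq\PP(U)\setminus\PP(V)$ be $s$-blocking, with $|S|\le(2-\eps)Q^{k-1}$. Then there is an $\F_p$-affine map $\sigma:B\to V$ such that $\langle(b,\sigma(b))\rangle\in S$ for at least $\eta|B|$ nonzero vectors $b\in B$.
\end{proposition}

Fix $Q$ and $\eps$, and take $\eta,s,k_0$ from the proposition. Implied constants may depend on $Q$ and $\eps$. Let $\phi$ be a 3-SAT formula with $n$ clauses, and let $h\ge2$ and $L\ge1$ be integer parameters. In Section~\ref{sec:test} we construct spaces $B=\F_Q^k$ and $V=\F_Q^m$, and a set $\cA\subseteq B\oplus V$ of \emph{accepted pairs}, with the following properties.

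\begin{enumerate}[Property (1):]
\item\label{p1} The set $\cA$ is closed under multiplication by nonzero elements of $\F_Q$.
\item\label{p2} If $\phi$ is satisfiable, there is an $\F_Q$-linear map $\sigma:B\to V$ with $(b,\sigma(b))\in\cA$ for all $b$.
\item\label{p3} If some $\F_p$-affine map $\sigma:B\to V$ has $(b,\sigma(b))\in\cA$ for at least $\eta|B|$ vectors $b$, then $\phi$ is satisfiable.
\item\label{p4} We have $h+L\le k=O(h+L)$ and $m=O(n/h+h^4+nh^2/L)$. Membership in $\cA$ is decidable in time $\poly(n,h,L)$. At least $|B|\cdot2^{(h^2+nh^2/L)/4-1}$ pairs $(b,v)\in\cA$ have $b\ne0$.
\end{enumerate}

The reduction outputs $k$ and the set
\[
\cP=\{\langle(b,v)\rangle:\ (b,v)\in\cA,\ b\ne0\}.
\]
By Properties (\ref{p1}) and (\ref{p4}), and since $r<2e_k<2|B|/(Q-1)$, its size $N$ satisfies
\begin{equation}\label{eq:size}
r\cdot2^{(h^2+nh^2/L)/4-2}\le N\le Q^{k+m}.
\end{equation}

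\begin{lemma}[Main]\label{lem:main}
Assume $k\ge k_0$. If $\phi$ is satisfiable, then $\cP$ contains all the points of a $k$-dimensional subspace. If $\phi$ is unsatisfiable, then $\cP$ contains no $s$-blocking set of size at most $(2-\eps)Q^{k-1}$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:bs} and~\ref{thm:main}]
Take $h=\lceil n^{1/7}\rceil$ and $L=h^3$. Then $k=\Theta(n^{3/7})$ and $m=O(n^{6/7})$. We may assume that $n$ is large, so that $k\ge k_0$ and, by \eqref{eq:size}, $N>r$. Enumerating $U$ lists $\cP$ in time $2^{O(n^{6/7})}$. Every blocking set is $s$-blocking, so Lemma~\ref{lem:main} proves Theorem~\ref{thm:bs}.

For Theorem~\ref{thm:main}, let $Q$ be a power of $p$ with $Q\ge2/\eps$, and apply Lemma~\ref{lem:tors} to $\cP$. By Lemma~\ref{lem:main} this is a correct reduction. Since $s$ is a constant, $k^2+sM=O(n^{6/7})$. So the degree of $\F$ and the running time are $2^{O(n^{6/7})}$. By \eqref{eq:size} we have $\log N=\Theta(n^{6/7})$, and hence $|\F|=2^{\poly(N)}$. An algorithm for $\gaprs(\eps)$ with running time $N^{c(\log N)^{1/6}}$ would decide $\phi$ in time $2^{O(cn)+o(n)}$. For small enough $c$ this contradicts ETH.
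\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If $\phi$ is satisfiable, take $\sigma$ from Property (\ref{p2}). Its graph is a $k$-dimensional subspace contained in $\cA$, and all its nonzero vectors have $b\ne0$. So its points lie in $\cP$.

Conversely, let $S\subseteq\cP$ be $s$-blocking and of size at most $(2-\eps)Q^{k-1}$. No point of $\cP$ lies in $V$, so Proposition~\ref{prop:affine} applies. It gives an $\F_p$-affine map $\sigma$ with $\langle(b,\sigma(b))\rangle\in\cP$ for at least $\eta|B|$ vectors $b$. By Property (\ref{p1}) these pairs $(b,\sigma(b))$ are accepted. By Property (\ref{p3}), $\phi$ is satisfiable.
\end{proof}

\subsection{Constructing the accepted pairs}\label{sec:test}

Put $\tau=\eta^2/2$, and let $q$ be the least power of $Q$ with $q>3\tau^{-6}$. The test is defined over the constant-size field $\F_q$. We then regard its questions and answers as vectors over $\F_Q$.

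\paragraph{Equations}
Let $X$ be a matrix of unknowns with $\ell=4\lceil n/h\rceil$ rows and $h$ columns. Give each clause four entries $x_1,x_2,x_3,x_4$ of its own, all in the same column. For $i\le3$, the value $x_i=1$ is meant to say that the $i$th literal of the clause is false. Impose
\[
x_i^2=x_i\quad(i=1,2,3),\qquad x_1x_2=x_4,\qquad x_3x_4=0 .
\]
Next, list the occurrences of each variable of $\phi$. If $x,x'$ are the entries of two consecutive occurrences, impose $x=x'$ when the literals have the same sign, and $x+x'=1$ otherwise. There are between $5n$ and $8n$ equations. They have a solution over $\F_q$ if and only if $\phi$ is satisfiable.

\paragraph{Quadratic forms}
Let $z=(z_1,\dots,z_h)$ and $y=(y_1,\dots,y_\ell)$ be variables. (From here to the end of Section~\ref{sec:props}, $y$ does not denote the received word.) To each equation we attach a quadratic form $\psi(z,y)$ and a monomial $\mu$ in $z$:
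\[
\begin{array}{l|l|l}
\text{equation}&\psi(z,y)&\mu\\ \hline
X_{aj}^2=X_{aj}&y_a^2-y_az_j&z_j^2\\
X_{aj}X_{a'j}=X_{a''j}&y_ay_{a'}-y_{a''}z_j&z_j^2\\
X_{aj}X_{a'j}=0&y_ay_{a'}&z_j^2\\
X_{aj}=X_{a'j'}&y_az_{j'}-y_{a'}z_j&z_jz_{j'}\\
X_{aj}+X_{a'j'}=1&y_az_{j'}+y_{a'}z_j-z_jz_{j'}&z_jz_{j'}
\end{array}
\]
In each case, including $j=j'$, a matrix $X$ satisfies the equation if and only if the coefficient of $\mu$ in $\psi(z,Xz)$ is zero.

Sort the equations by their monomial, and split each class into as few \emph{groups} of size at most $L$ as possible. The number $G$ of groups satisfies
\begin{equation}\label{eq:groups}
\max(1,n/L)\le G\le h^2+8n/L .
\end{equation}
Group $g$ has a monomial $\mu_g$ and forms $\psi_{g,1},\dots,\psi_{g,L}$, where short groups are filled with zero forms. Similarly, we cut a vector $y\in\F_q^\ell$ into \emph{blocks} $y^{(1)},\dots,y^{(\lceil\ell/L\rceil)}\in\F_q^L$, filling the last block with zeros.

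\paragraph{The test}
A question is a pair $(z,t)\in B=\F_q^h\times\F_q^L$. An answer consists of
\begin{itemize}
\item a vector $y\in\F_q^\ell$;
\item a vector $v_\nu\in\F_q^h$ for each block index $\nu$;
\item for each group $g$, a quadratic form $C_g$ in $h$ variables over $\F_q$ in which the coefficient of $\mu_g$ is zero.
\end{itemize}
The answers form a vector space $V$. A pair is accepted if
\begin{align}
t\cdot y^{(\nu)}&=v_\nu\cdot z&&\text{for every }\nu,\label{eq:lin}\\
\sum_{i=1}^Lt_i\,\psi_{g,i}(z,y)&=C_g(z)&&\text{for every }g.\label{eq:quad}
\end{align}

\section{Verifying Properties \ref{p1}, \ref{p2}, \ref{p3}, \ref{p4}}\label{sec:props}

\begin{lemma}\label{lem:easy}
The set $\cA$ has Properties (\ref{p1}), (\ref{p2}) and (\ref{p4}).
\end{lemma}

\begin{lemma}\label{lem:sound}
The set $\cA$ has Property (\ref{p3}).
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:easy}}

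In the coordinates of the question and the answer together, \eqref{eq:lin} is homogeneous of degree $2$ and \eqref{eq:quad} is homogeneous of degree $3$. This gives Property (\ref{p1}).

For Property (\ref{p2}), let $X$ solve the equations. Let $X^{(\nu)}$ be the $L\times h$ matrix with $(Xz)^{(\nu)}=X^{(\nu)}z$. Answer the question $(z,t)$ by
\[
y=Xz,\qquad v_\nu=(X^{(\nu)})^{\mathsf T}t,\qquad C_g(\mathbf z)=\sum_{i=1}^Lt_i\,\psi_{g,i}(\mathbf z,X\mathbf z),
\]
where $\mathbf z$ is a vector of $h$ formal variables. The coefficient of $\mu_g$ in $C_g$ is zero because $X$ is a solution. The answer is an $\F_q$-linear function of $(z,t)$, and it satisfies \eqref{eq:lin} and \eqref{eq:quad}.

For Property (\ref{p4}), the dimensions of $B$ and $V$ over $\F_q$ are $h+L$ and $\ell+\lceil\ell/L\rceil h+m_0$, where $m_0=G\cdot(\binom{h+1}2-1)$ is the dimension of the space of tuples $(C_g)$. With \eqref{eq:groups} this gives the bounds on $k$ and $m$. The test runs in polynomial time. Finally, every pair with $z=0$ and $y=0$ is accepted, whatever $t$, $v_\nu$ and $C_g$ are. So at least $(q^L-1)q^{h+m_0}\ge|B|q^{m_0}/2$ accepted pairs have a nonzero question. By \eqref{eq:groups}, $m_0\ge Gh^2/2\ge(h^2+nh^2/L)/4$. \qed

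\subsection{Proof of Lemma~\ref{lem:sound}}

Let $\sigma$ be an $\F_p$-affine map that is accepted on at least an $\eta$ fraction of the questions. Each component of $\sigma(z,t)$ is the sum of a function of $z$ and a function of $t$. We write
\[
y=y'(z)+y''(t),\qquad v_\nu=v'_\nu(z)+v''_\nu(t),\qquad C_g=C'_{g,z}+C''_{g,t},
\]
and distribute the constant terms so that $y'$ and all the $v''_\nu$ are additive.

Let $T_z\subseteq\F_q^L$ be the set of $t$ such that $\sigma$ is accepted on $(z,t)$. By the Cauchy-Schwarz inequality, the density of $T_z\cap T_{z^*}$ is at least $\eta^2=2\tau$ on average over independent uniform $z,z^*$. Fix $z^*$ for which the average over $z$ is at least $2\tau$. Call $z$ \emph{good} if $T_z\cap T_{z^*}$ has density at least $\tau$. At least a $\tau$ fraction of all $z$ are good.

The map $y'$ is only known to be additive. We first show that on good vectors it is given by a matrix over $\F_q$.

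\begin{claim}\label{claim:matrix}
There are $X\in\F_q^{\ell\times h}$ and $y_0\in\F_q^\ell$ such that $y'(z)=Xz+y_0$ for every good $z$.
\end{claim}

\begin{proof}
Let $\mathcal G=\{z-z^*:z\text{ good}\}$, and take $\zeta=z-z^*\in\mathcal G$. For $t\in T_z\cap T_{z^*}$, subtracting \eqref{eq:lin} for $(z^*,t)$ from \eqref{eq:lin} for $(z,t)$ gives
\[
t\cdot y'(\zeta)^{(\nu)}-v''_\nu(t)\cdot\zeta=v'_\nu(z)\cdot z-v'_\nu(z^*)\cdot z^*\qquad\text{for every }\nu .
\]
The left side is additive in $t$, and the right side does not depend on $t$. So the additive subgroup
\[
H_\zeta=\{t\in\F_q^L:\ t\cdot y'(\zeta)^{(\nu)}=v''_\nu(t)\cdot\zeta\ \text{ for every }\nu\}
\]
contains a translate of $T_z\cap T_{z^*}$, and has index at most $1/\tau$.

We deduce that for $\zeta_1,\dots,\zeta_6\in\mathcal G$ and $c_1,\dots,c_6\in\F_q$,
\begin{equation}\label{eq:six}
\sum_ic_i\zeta_i=0\quad\Longrightarrow\quad\sum_ic_i\,y'(\zeta_i)=0 .
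\end{equation}
Indeed, every $t\in\bigcap_iH_{\zeta_i}$ satisfies $t\cdot\sum_ic_iy'(\zeta_i)^{(\nu)}=v''_\nu(t)\cdot\sum_ic_i\zeta_i=0$. The intersection has density at least $\tau^6>1/q$, so it lies in no $\F_q$-hyperplane. Hence every block of $\sum_ic_iy'(\zeta_i)$ is zero.

Every $z\in\F_q^h$ can be written as $c_1\zeta_1+c_2\zeta_2$ with $\zeta_1,\zeta_2\in\mathcal G$. For $z=0$ this is clear. For $z\ne0$ it holds because $|\mathcal G|>q^{h-1}$, so two distinct elements of $\mathcal G$ lie in the same coset of $\F_qz$. Define $Xz=c_1y'(\zeta_1)+c_2y'(\zeta_2)$. By \eqref{eq:six}, this does not depend on the representation, and it is additive in $z$. It also commutes with scalars. So $X$ is an $\F_q$-linear map that agrees with $y'$ on $\mathcal G$. Take $y_0=y'(z^*)-Xz^*$.
\end{proof}

\begin{claim}\label{claim:solves}
The matrix $X$ satisfies all the equations.
\end{claim}

\begin{proof}
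Suppose that $X$ violates an equation of group $g$. Let $E_i$ be the coefficient of $\mu_g$ in $\psi_{g,i}(\mathbf z,X\mathbf z)$, so that $E\in\F_q^L$ is nonzero. For $t\in\F_q^L$ define the polynomial
\[
\Psi_t(\mathbf z)=\sum_{i=1}^Lt_i\,\psi_{g,i}\bigl(\mathbf z,\ X\mathbf z+y_0+y''(t)\bigr)-C''_{g,t}(\mathbf z).
\]
It has degree at most $2$. Its coefficient at $\mu_g$ is $t\cdot E$, because the constant shift does not affect the terms of degree $2$, and $\mu_g$ does not occur in $C''_{g,t}$.

Choose $z,t,t'$ independently and uniformly. With probability at least $\tau^3$, the vector $z$ is good and $t,t'\in T_z$. In that case \eqref{eq:quad} and Claim~\ref{claim:matrix} give $\Psi_t(z)=C'_{g,z}(z)=\Psi_{t'}(z)$. On the other hand, $(t-t')\cdot E=0$ has probability $1/q$. When it does not hold, $\Psi_t-\Psi_{t'}$ is a nonzero polynomial of degree at most $2$, and vanishes at $z$ with probability at most $2/q$ by the Schwartz-Zippel lemma. Thus $\tau^3\le3/q$, contrary to the choice of $q$.
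\end{proof}

By Claim~\ref{claim:solves}, $\phi$ is satisfiable. This proves Lemma~\ref{lem:sound}. \qed

\section{Proofs of the Helper Propositions \ref{prop:blocking} and \ref{prop:affine}}\label{sec:helpers}

\begin{proof}[Proof of Proposition~\ref{prop:blocking}]
Let $w=|S|$, and write $A_S=Y^{e_k}\Omega+R$ with $\deg_YR<e_k$. The polynomial $\Omega$ is monic in $Y$. For a subspace $W$, let $\nu(W)=|S\cap\PP(W)|$, and let $\omega(W)$ be the order of vanishing at $Y=0$ of $\Omega$ modulo $I_W$. If $W\subseteq W'$, then $\omega(W)\le\omega(W')$, and a set that is lacunary modulo $W$ is lacunary modulo $W'$.

We prove the following stronger statement by induction on $j$. If $S$ is lacunary modulo a subspace $W$ of codimension $j\le k-1$, then
\begin{equation}\label{eq:induction}
\nu(W)\ge\omega(W)+e_{k-j}.
\end{equation}
For $j=0$ we have $W=U$. Modulo $I_U$ we get $A_S=Y^w$ and $\Omega=Y^{w-e_k}$, so \eqref{eq:induction} holds with equality.

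Let $j\ge1$, and suppose that $\nu(W)<\omega(W)+e_{k-j}$. The points of $U/W$ correspond to the subspaces $W'\supset W$ of codimension $j-1$. For each of them, the induction hypothesis gives
\[
\nu(W')-\nu(W)>\omega(W')-\omega(W)+e_{k-j+1}-e_{k-j}\ge Q^{k-j}.
\]
So every point of $U/W$ is the image of at least $Q^{k-j}$ points of $S$.

Denote reduction modulo $I_W$ by a bar. Let $\Lambda$ be the polynomial of Fact~\ref{fact:ore} for the space $U/W$, embedded in the domain $\F_Q[\Theta]/I_W$. For $P\notin\PP(W)$, the factor $Y-\bar a_P$ of $\bar A_S$ is the factor of $\Lambda$ that belongs to the image of $P$. Therefore
\[
\bar A_S=A^*\cdot\Lambda^{Q^{k-j}}
\]
for a monic polynomial $A^*$. Raising to the power $Q^{k-j}$ is additive. So by Fact~\ref{fact:ore}, $\Lambda^{Q^{k-j}}$ has leading term $Y^{e_k-e_{k-j}}$, and its other terms have degree smaller by at least $Q^{k-j}(e_j-e_{j-1})=Q^{k-1}$. It follows that
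\[
\deg\bigl(\bar A_S-Y^{e_k-e_{k-j}}A^*\bigr)\le w-Q^{k-1}.
\]
Since $S$ is lacunary modulo $W$, we also have $\deg(\bar A_S-Y^{e_k}\bar\Omega)\le w-Q^{k-1}$. Subtracting, we find that
\[
Y^{e_k-e_{k-j}}\bigl(A^*-Y^{e_{k-j}}\bar\Omega\bigr)
\]
has degree at most $w-Q^{k-1}$. But $w-Q^{k-1}<Q^{k-1}\le e_k-e_{k-j}$. Hence $A^*=Y^{e_{k-j}}\bar\Omega$, that is,
\[
\bar A_S=Y^{e_{k-j}}\,\bar\Omega\,\Lambda^{Q^{k-j}} .
\]
The left side vanishes at $Y=0$ to order exactly $\nu(W)$, and $\Lambda(0)\ne0$. Thus $\nu(W)=e_{k-j}+\omega(W)$, which contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
We first fix the constants. Let $\delta=\eps/32$, $I=\lceil2/\delta\rceil$ and $C_0=1$. Given $C_i$, let $s_i$ be the least positive integer with
\begin{equation}\label{eq:si}
\bigl(12(Q+1)C_i+2C_i^2\bigr)Q^{-s_i}\le\eps ,
\end{equation}
and put $C_{i+1}=\lceil2Q^{s_i}/\delta\rceil>C_i$. Let $s=\max_{i<I}s_i$. Write $\kappa=Q^{-(k-1)}$, and choose $k_0>s$ so that $12\kappa\le\eps$ for $k\ge k_0$.

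No point of $S$ lies in $V$, so each projects to a point of $B$. This divides $S$ into \emph{fibers}. Since $\kappa|S|<2$, there is $0\le i<I$ such that at most $\delta/\kappa$ points lie in fibers whose size is in $(C_i,C_{i+1}]$. Fix this $i$ and write $C=C_i$. Call a fiber, and its points, \emph{light} if its size is at most $C$, \emph{heavy} if its size exceeds $C_{i+1}$, and \emph{medium} otherwise. Let $S_0$ be the set of light points.

A set of points has \emph{type} $(\rho,\bar\rho)$ if its span has dimension $\rho$ and the projection of the span to $B$ has dimension $\bar\rho$.

\begin{claim}\label{claim:triples}
There are at least $\eps\kappa^{-2}$ ordered triples of distinct light points of type $(2,2)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:triples}]
Choose linear maps $\Phi_1:B\to\F_Q^{k-1-s_i}$ and $\Phi_2:U\to\F_Q^{s_i}$ independently and uniformly. Let $W$ be the $s_i$-standard subspace that they define. A set of points of type $(\rho,\bar\rho)$ lies in $W$ with probability
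\begin{equation}\label{eq:type}
Q^{-(k-1-s_i)\bar\rho-s_i\rho}=\kappa^{\bar\rho}\,Q^{-s_i(\rho-\bar\rho)} .
\end{equation}
A single point of $S$ has type $(1,1)$, so $W$ contains a medium point with probability at most $\delta$. There are at most $2/(\kappa C_{i+1})$ heavy fibers. The subspace $W$ can meet a given fiber only if $\Phi_1$ vanishes on the corresponding point of $B$, which has probability $\kappa Q^{s_i}$. So $W$ contains a heavy point with probability at most $2Q^{s_i}/C_{i+1}\le\delta$.

Let $\xi=|S_0\cap\PP(W)|$. Since $S$ is $s$-blocking and $s_i\le s$, the subspace $W$ always contains a point of $S$. Hence $\Pr[\xi=0]\le2\delta$. Consider the identity
\[
(\xi-1)(\xi-4)^2=\xi(\xi-1)(\xi-2)-6\xi(\xi-1)+16\xi-16 .
\]
The left side equals $-16$ when $\xi=0$ and is nonnegative otherwise. So its expectation is at least $-32\delta=-\eps$. Put $\lambda=\E\xi=\kappa|S_0|\le2-\eps$. By \eqref{eq:type}, any two distinct light points both lie in $W$ with probability at least $\kappa^2$. Thus $\E[\xi(\xi-1)]\ge\lambda^2-2\kappa$, and
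\begin{align}
\E[\xi(\xi-1)(\xi-2)]&\ge6\lambda^2-16\lambda+16-12\kappa-\eps\notag\\
&=\lambda^3+(2-\lambda)\bigl((2-\lambda)^2+4\bigr)-12\kappa-\eps\ \ge\ \lambda^3+2\eps .\label{eq:third}
\end{align}

The same expectation is the sum of \eqref{eq:type} over all ordered triples of distinct light points. We bound the contribution of each type other than $(2,2)$.
\begin{itemize}
\item Triples of type $(3,3)$ contribute at most $|S_0|^3\kappa^3=\lambda^3$.
\item In a triple of type $(3,2)$, some two points lie in different fibers, and they leave at most $Q+1$ possible fibers for the third. There are at most $3|S_0|^2(Q+1)C$ such triples. They contribute at most $12(Q+1)CQ^{-s_i}$.
\item A triple with $\bar\rho=1$ lies in one fiber and has $\rho\ge2$. There are at most $|S_0|C^2$ such triples. They contribute at most $2C^2Q^{-s_i}$.
\end{itemize}
By \eqref{eq:si} these sum to at most $\lambda^3+\eps$. By \eqref{eq:third}, the triples of type $(2,2)$ contribute at least $\eps$. Each of them contributes $\kappa^2$.
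\end{proof}

For each nonzero $b\in B$ whose fiber is light and nonempty, there are between $1$ and $C$ vectors $(b,v)$ that span a point of $S_0$. Choose one of them uniformly, independently for different $b$. Let $\Gamma\subseteq U$ be the set of chosen vectors. The projection to $B$ is injective on $\Gamma$.

Each triple in Claim~\ref{claim:triples} consists of three distinct points of a two-dimensional space. So it can be written as $(\langle u_1\rangle,\langle u_2\rangle,\langle u_1+u_2\rangle)$. Since its type is $(2,2)$, the vectors $u_1,u_2,u_1+u_2$ have distinct projections to $B$. They are therefore all chosen with probability at least $C^{-3}$. Different triples give different pairs $(u_1,u_2)$, and $\kappa^{-1}=|B|/Q$. Hence we can fix $\Gamma$ so that
\[
\bigl|\{(u_1,u_2)\in\Gamma^2:\ u_1+u_2\in\Gamma\}\bigr|\ge\beta|B|^2,\qquad\text{where }\beta=\eps Q^{-2}C_I^{-3}.
\]
In particular $\sqrt\beta\,|B|\le|\Gamma|\le|B|$. By the Cauchy-Schwarz inequality, $u_1+u_2=u_3+u_4$ has at least $(\beta|B|^2)^2/|\Gamma|\ge\beta^2|\Gamma|^3$ solutions in $\Gamma$.

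Apply Theorem~\ref{thm:bsg} with parameter $\beta^2$. We get $\beta'>0$, depending only on $Q$ and $\eps$, and an $\F_p$-subspace $H\subseteq U$ with $|H|\le|\Gamma|/\beta'$, such that a coset of $H$ contains at least $\beta'|\Gamma|$ elements of $\Gamma$. The projection of $H$ to $B$ has size at least $\beta'|\Gamma|$, so $|H\cap V|\le\beta'^{-2}$. Write $H=H'\oplus(H\cap V)$ over $\F_p$. Some coset of $H'$ then contains at least $\beta'^3|\Gamma|$ elements of $\Gamma$. Since $H'\cap V=0$, this coset is the graph of an $\F_p$-affine map defined on an $\F_p$-affine subspace of $B$. Extend it to an $\F_p$-affine map $\sigma:B\to V$. The proposition holds with $\eta=\beta'^3\sqrt\beta$.
\end{proof}

\section{Reduction to Codes of Large Redundancy}\label{sec:large}

The redundancy $r$ is about $2Q^{k-1}$, so to make it large we need long questions. Lemma~\ref{lem:theta} is then too slow, and we choose $\theta$ at random.

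\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $Q\ge2/\eps$ be a power of $p$. Construct $\cP$ as in Section~\ref{sec:reduction}, with $h=\lceil n^{1/5}\rceil$ and $L=c_0h^4$ for an integer constant $c_0\ge1$. By Property (\ref{p4}) we have $k\ge c_0h^4$ and $m=O(h^4)$, where the implied constant does not depend on $c_0$. Choose $c_0$ so that $\gamma k\ge m+1$. Then
\[
r\ge Q^{k-1}\ge Q^{(1-\gamma)(k+m)}\ge N^{1-\gamma}.
\]
We may assume that $n$ is large. Then $k\ge k_0$, and \eqref{eq:size} gives $N>r$. Both $M$ and $\log N$ are $\Theta(n^{4/5})$.

Let $\F$ be the field of size $Q^{3N+M}$, and choose $\theta\in\F^M$ uniformly. Call $\theta$ \emph{bad} if its coordinates are linearly dependent over $\F_Q$, or if there is a set $S\subseteq\cP$ with $e_k\le|S|<2Q^{k-1}$ whose middle coefficients all vanish at $\theta$ but are not all zero as polynomials. These coefficients have degree at most $QN$. By the Schwartz-Zippel lemma and a union bound,
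\[
\Pr[\theta\text{ is bad}]\le\frac{Q^M+2^N\cdot QN}{Q^{3N+M}}\le2^{-N}.
\]
If the coordinates of $\theta$ are dependent, replace them by any independent ones. Output the instance $(\cD,K,y)$ of Section~\ref{sec:prelim}. This takes time $\poly(N)=2^{O(n^{4/5})}$.

If $\phi$ is satisfiable, the output is a YES instance by Lemma~\ref{lem:main}, Lemma~\ref{lem:code}(a) and \eqref{eq:thresholds}. Now suppose that $\theta$ is not bad and that the distance is at most $(1-\eps)r$. By Lemma~\ref{lem:code}(b) and \eqref{eq:thresholds}, some $S\subseteq\cP$ of size at most $(2-\eps)Q^{k-1}$ has all its middle coefficients equal to zero. It is lacunary modulo every subspace, so it is blocking by Proposition~\ref{prop:blocking}. By Lemma~\ref{lem:main}, $\phi$ is satisfiable. The lower bound on the running time follows because $(\log N)^{5/4}=O(n)$.
\end{proof}

\section{Conclusion}

Under ETH, the best approximation factor achievable in polynomial time for the nearest Reed-Solomon codeword is exactly $2$. We do not know whether $\gaprs(\eps)$ is NP-hard for every $\eps$. A different source of close codewords would be needed, since one can test whether $\cP$ contains a $k$-dimensional subspace in time $N^{O(\log N)}$. It is also open whether Corollary~\ref{cor:two} holds over prime fields, where subspace polynomials are not available, or over fields of size $\poly(N)$. Finally, one may ask for the best approximation factor at a fixed rate $R$ in small characteristic. It lies between $1$ and $1+\sqrt R$.

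\end{document}
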